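\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator*{\EE}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}

\title{The large sieve density theorem beyond the exponent $12/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the primitive Dirichlet $L$-functions of conductor at most $Q$ have altogether $O((Q^2T)^{26(1-\sigma)/11+\varepsilon})$ zeros of real part at least $\sigma$ and height at most $T$, \emph{uniformly} in $Q$ and $T$. This lowers the exponent $12/5$ obtained by Huxley in 1975. The main step is a large values estimate for Dirichlet polynomials twisted by characters to \emph{varying} moduli.
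\end{abstract}

\maketitle

\section{Introduction}

Since the work of Bombieri \cite{Bo} and Gallagher \cite{Ga}, density estimates for the zeros of all Dirichlet $L$-functions up to a given conductor have been a basic substitute for the generalized Riemann hypothesis. Let $N(\sigma,T,\chi)$ count the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$. This paper concerns the quantity
\[
\mathcal N(\sigma;Q,T)=\sum_{q\le Q}\ \sumstar_{\chi \bmod q}N(\sigma,T,\chi),
\]
where the star restricts to primitive characters. The size of the family is measured by
\[
D=Q^2T,
\]
and one looks for the least $A$ such that $\mathcal N(\sigma;Q,T)\ll D^{A(1-\sigma)+\varepsilon}$ for all $Q,T\ge1$ and $1/2\le\sigma\le1$. The density hypothesis predicts $A=2$.

Montgomery \cite{Mo} obtained $A=5/2$, and Huxley \cite{Hu2} obtained $A=12/5$. Their results are collected in the grand density theorem \cite[Theorem 10.4]{IK}, which gives
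\begin{equation}\label{classical}
\mathcal N(\sigma;Q,T)\ll D^{\max(2,c(\sigma))(1-\sigma)+\varepsilon},\qquad c(\sigma)=\min\Big(\frac3{2-\sigma},\frac3{3\sigma-1}\Big).
\end{equation}
The value $12/5$ is attained at $\sigma=3/4$. Later progress has required some relation between $Q$ and $T$. Heath-Brown \cite{HB1} proved the bound $(Q^2T^{6/5})^{20(1-\sigma)/9+\varepsilon}$, which wins at $\sigma=3/4$ when $T<Q^{4/3}$. For $Q=1$, Guth--Maynard \cite{GM} recently reached the exponent $30/13$. Chen--Gupta--Li \cite{CGL} extended their method to a single modulus and showed that
\[
\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll (qT)^{\varepsilon}\big((q^{7/3}T^2)^{1-\sigma}+(qT)^{30(1-\sigma)/13}\big).
\]
Summed over $q\le Q$, this wins at $\sigma=3/4$ when $T>Q^{49/3}$. As far as we know, $12/5$ has remained the best exponent valid for all $Q$ and $T$.

We improve it as follows.

\begin{theorem}\label{MainThm}
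Let $Q,T\ge1$ and $1/2\le\sigma\le1$. For every $\varepsilon>0$,
\[
\sum_{q\le Q}\ \sumstar_{\chi \bmod q}N(\sigma,T,\chi)\ll_\varepsilon (Q^2T)^{\frac{26}{11}(1-\sigma)+\varepsilon}.
\]
\end{theorem}

Here $26/11=2.3636\ldots$, and the theorem is stronger than \eqref{classical} for $19/26<\sigma<59/78$. It comes from an estimate for Dirichlet polynomials with arbitrary bounded coefficients. By a \emph{point} we mean a pair $w=(\chi,t)$ of a Dirichlet character and a real number, and we write $w(n)=\chi(n)n^{it}$. A set of points is \emph{well-spaced} if any two distinct points with the same character have $|t-t'|\ge1$. A \emph{$(Q,T)$-set} is a well-spaced set of points with $\chi$ primitive of conductor at most $Q$ and $|t|\le T$.

\begin{theorem}\label{LVThm}
Let $\eta>0$, $D^\eta\le M\le (QT)^{1/2}$ and $1/2\le\sigma\le59/78$. Suppose that $|a_n|\le1$, and that $W$ is a $(Q,T)$-set with
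\begin{equation}\label{large}
\Big|\sum_{M<n\le2M}a_nw(n)\Big|\ge M^\sigma\qquad\text{for all }w\in W.
\end{equation}
Then $|W|\ll_{\eta,\varepsilon}D^{\frac{26}{11}(1-\sigma)+\varepsilon}$.
\end{theorem}

We follow the strategy of Guth--Maynard \cite{GM}, who bound the cubic trace of a Gram matrix in terms of additive energy, and then bound the energy with a theorem of Heath-Brown \cite{HB2}. The closest earlier work is its adaptation to one modulus in \cite{CGL}. Two further ingredients are needed when the modulus varies. The first is an estimate for the cubic trace with three unrelated moduli, in which one of the three is summed by the divisor bound. The second addresses the fact that each modulus carries too few points for the usual energy bound to say anything. We therefore use a polynomial to control the energy, and its \emph{square} to control the trace.

\vspace{2ex}
\textbf{Notation.} The relation $n\sim M$ stands for $M<n\le2M$. We write $X\lessapprox X'$ if $X\ll_\varepsilon D^\varepsilon X'$ for every $\varepsilon>0$. We may assume that $D$ is large, and all lengths and moduli are bounded by a fixed power of $D$. The divisor function is $\tau(n)$, the reduced denominator of a rational number $\alpha$ is $\den(\alpha)$, and the distance from a real number $y$ to $\ZZ$ is $\|y\|$. The symbol $\EE_{a\,(c)}$ denotes the average over the reduced residues $a$ modulo $c$.

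\section{Proof sketch}

Take $\sigma=3/4$. Zeros are detected by Dirichlet polynomials of length $M\le(QT)^{1/2}$. The large sieve, applied to a suitable power, beats $|W|\le D^{3/5}$ unless $M\approx D^{2/5}$. So suppose that $M=D^{2/5}$ and $|W|=D^{3/5}$. This forces $Q\le D^{1/5}$, and the hardest case is $Q=D^{1/5}$, that is, $T=Q^3$.

Squaring the polynomial gives one of length $N=M^2$, and shows that the Gram matrix $\sum_{n\asymp N}w(n)\overline{w'(n)}$ has an eigenvalue of size $|W|N^{1/2}=D$. Let $G_1$ be this matrix with its diagonal removed. We would like to prove that $\tr G_1^3$ is smaller than $D^3$.

Let $W_q$ be the set of points of conductor $q$, and put
\begin{equation}\label{Rdef}
R_q(v,a)=\sum_{(\chi,t)\in W_q}\chi(a)v^{it}.
\end{equation}
Assume for now that the three moduli in the trace are coprime and of size $Q$. Poisson summation introduces frequencies $m_1,m_2,m_3$ of size $H=D/N$. Each character occurs once with its conjugate, so the Gauss sums cancel. What remains is a product
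\[
R_{q_3}(v_1,b_1)\,R_{q_1}(v_3,b_3)\,R_{q_2}(v_1/v_3,b_1\overline{b_3}),
\]
up to conjugation, averaged subject to
\[
m_1q_1v_1+m_2q_2+m_3q_3v_3\approx0,\qquad m_1q_1b_1+m_2q_2+m_3q_3b_3\equiv0 \bmod q_1q_2q_3.
\]
By symmetry and the inequality of the means, we may replace the product by $|R_{q_3}||R_{q_1}|^2$. Now $q_2$ matters only as a divisor of the integer $m_2q_2$, and this integer drops out when we subtract the two conditions. We are left with $m_1y_1+m_3y_3\approx0$ in $\RR/\ZZ$, where $y_1=(v_1-b_1)/q_3$ and $y_3=(v_3-b_3)/q_1$. Fourier series on the circle then give
\begin{equation}\label{sketch}
\tr G_1^3\lessapprox D^2Q^{1/2}|W|^{3/2}+DN|W|^2\mathcal E^{1/2},
\end{equation}
where $\mathcal E\ll 1$ is the additive energy of a typical $W_q$ divided by $|W_q|^3$.

For $Q=D^{1/5}$ the two terms in \eqref{sketch} are $D^3$ and $D^3\mathcal E^{1/2}$. The first is improved by Huxley's subdivision of the range of $t$ \cite{Hu1}. Indeed, dividing $T$ and $|W|$ by $B$ divides that term by $B^{7/2}$, but divides the target by only $B^3$. For the second we need a power saving in $\mathcal E$. Since $|W_q|\le N^{1/2}$, the polynomial of length $N$ gives no such saving. The original polynomial of length $M$ is also large on $W_q$, however, and $|W_q|$ is much bigger than $M^{1/2}$. This does give a saving, and balancing it against the subdivision leads to $26/11$.

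In Section \ref{sec:setup} we deduce both theorems from Proposition \ref{prop:LV} on large values and Proposition \ref{prop:energy} on energy. Section \ref{sec:prelim} contains the mean value estimates. Proposition \ref{prop:LV} is proved in Section \ref{sec:LV}, apart from the bound for the cubic trace, which is proved for arbitrary moduli in Section \ref{sec:cubic}. Section \ref{sec:energy} treats the energy.

\section{Set up and key propositions}\label{sec:setup}

Smooth weights will be removed in the following way. If $\omega$ is a function on $[1/2,4]$ with $\omega^{(j)}\ll_j1$ for all $j\ge0$, then Mellin inversion after a smooth truncation gives
\begin{equation}\label{separate}
\omega(y)=\int_\RR\kappa(v)y^{iv}\,dv\quad(1\le y\le2),\qquad \kappa(v)\ll_A(1+|v|)^{-A}.
\end{equation}
We begin with the standard zero detection method of \cite[Chapter 12]{Mo}, arranged so that only short polynomials occur.

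\begin{lemma}[Zero detection]\label{lem:detect}
Let $0<\eta<1/200$ and $2/3\le\sigma\le1$, and let $D$ be large in terms of $\eta$. There are $M\in[D^\eta,(QT)^{1/2}D^\eta]$, coefficients $|a_n|\le1$ and a $(Q,TD^{2\eta})$-set $W$ such that
\[
\mathcal N(\sigma;Q,T)\ll D^\eta(1+|W|),\qquad \Big|\sum_{n\sim M}a_nw(n)\Big|\ge M^{\sigma-21\eta}\quad(w\in W).
\]
\end{lemma}

\begin{proof}
Put $X=D^\eta$, $Z=(QT)^{1/2}\ge D^{1/4}$ and $\mathcal L=\log D$. Let
\[
M_X(s,\chi)=\sum_{n\le X}\mu(n)\chi(n)n^{-s},\qquad \mu_X(n)=e^{-n/Z}\sum_{d\mid n,\ d\le X}\mu(d).
\]
For a zero $\rho=\beta+i\gamma$ counted by $\mathcal N(\sigma;Q,T)$ we have
\[
e^{-1/Z}+\sum_{n>X}\frac{\mu_X(n)\chi(n)}{n^{\rho}}=\frac1{2\pi i}\int_{(2)}L(\rho+s,\chi)M_X(\rho+s,\chi)Z^s\Gamma(s)\,ds.
\]
Move the contour to $\Re s=1/2-\beta$. There is no pole at $s=0$. The pole of $\zeta$ contributes $o(1)$ once we discard its $O(\mathcal L^3)$ zeros with $|\gamma|\le\mathcal L^2$. On the new line $M_X\ll X^{1/2}$, so each remaining zero satisfies one of
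\begin{align}
&\Big|\sum_{X<n\le Z\mathcal L^2}\mu_X(n)\chi(n)n^{-\rho}\Big|\ge\frac14,\label{classI}\\
&\max_{|t-\gamma|\le\mathcal L^2}|L(\tfrac12+it,\chi)|\gg Z^{\sigma-1/2}X^{-1/2}.\label{classII}
\end{align}

In case \eqref{classI}, split the sum dyadically and remove $(n/M)^{-\beta}$ by \eqref{separate}. This gives $M\in[X,Z\mathcal L^2]$ and $t$ with $|t-\gamma|\le D^{\eta/2}$ such that
\[
\Big|\sum_{n\sim M,\ n\le Z\mathcal L^2}\mu_X(n)\chi(n)n^{-it}\Big|\gg M^\sigma/\mathcal L.
\]
After the coefficients are normalized by the divisor bound, the sum is at least $M^{\sigma-\eta}$.

In case \eqref{classII}, the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} gives
\[
|L(\tfrac12+it,\chi)|\ll1+\Big|\sum_n\frac{\chi(n)\omega(n)}{n^{1/2+it}}\Big|,\qquad y^j\omega^{(j)}(y)\ll_{j,A}\Big(1+\frac y{\sqrt{q(1+|t|)}}\Big)^{-A}.
\]
The terms $n>ZD^\eta$ are negligible. The terms $n\le D^{1/20}$ contribute $O(D^{1/40})$, which is of smaller order than the right side of \eqref{classII}. A dyadic decomposition and \eqref{separate} now give $M\in[D^{1/20},ZD^\eta]$ and $t$ with $|t-\gamma|\le 2D^{\eta/2}$ such that
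\[
\Big|\sum_{n\sim M}\chi(n)n^{-it}\Big|\gg \frac{M^{1/2}Z^{\sigma-1/2}}{X^{1/2}\mathcal L}\ge\frac{M^\sigma}{D^{\eta}\mathcal L}.
\]
So this sum is at least $M^{\sigma-21\eta}$.

We have attached to each zero one of $O(\mathcal L)$ polynomials and a point $(\chi,-t)$. Each $L(s,\chi)$ has $O(\mathcal L)$ zeros in a unit range of ordinates. We take the most popular polynomial and a maximal well-spaced subset of its points.
\end{proof}

For a $(Q,T)$-set $W$, recall that $W_q$ consists of the points of conductor $q$. Its additive energy is
\[
E(W_q)=\#\{(w_1,\dots,w_4)\in W_q^4:\ \chi_1\chi_2=\chi_3\chi_4,\ |t_1+t_2-t_3-t_4|\le1\}.
\]
Since $W_q$ is well-spaced, $E(W_q)\ll|W_q|^3$. The two theorems rest on the next two propositions.

\begin{prop}\label{prop:LV}
Let $Q^3\le N\le D$, $V>0$ and $|b_n|\le1$. Let $W$ be a non-empty $(Q,T)$-set on which $|\sum_{N<n\le4N}b_nw(n)|\ge V$. Suppose that every non-empty $W_q$ satisfies $k\le|W_q|<2k$ and $E(W_q)\le\mathcal Ek^3$. Then
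\[
|W|\lessapprox\frac{N^2}{V^2}+\frac{N^5\Theta}{V^6}+\frac{D^{4/3}Q^{1/3}N^2}{V^4}+\frac{DN^4\mathcal E^{1/2}}{V^6},
\]
where $\Theta^6=1+(D/N)^6|W|^{-1}+D^{1/2}|W|^{-3/4}$.
\end{prop}

\begin{prop}\label{prop:energy}
Let $1\le M\le D$ and $|a_n|\le 1$, and let $W$ be a $(Q,T)$-set satisfying \eqref{large}. If $k=|W_q|\ge1$, then
\[
\frac{E(W_q)}{k^3}\lessapprox M^{1-2\sigma}\Lambda^{1/2}+(M^{1-2\sigma}\Lambda)^{8/5},\qquad\text{where }\Lambda=1+\frac Mk+\frac{(qT)^{1/2}}{k^{3/4}}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{LVThm}]
Write $D=Y^{33}$ and $\theta=2\sigma-1\in[0,20/39]$. Our goal is $|W|\lessapprox Y^{39(1-\theta)}$. For bounded $j\geq 1$, the large sieve (Lemma \ref{lem:LS}) applied to the $j$th power of the polynomial gives
\begin{equation}\label{power}
|W|\lessapprox M^{j(1-\theta)}+DM^{-j\theta}.
\end{equation}
If $M\le Y^{13}$, take the largest $j$ with $M^j\le Y^{39}$. Then $3\le j\ll1/\eta$, and hence $M^j\ge Y^{117/4}$. Since $33-117\theta/4\le39(1-\theta)$ for $\theta\le8/13$, the bound \eqref{power} is sufficient.

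Now let $N=M^2=Y^\nu$ with $\nu>26$. From $N\le QT=D/Q$ we obtain
\[
\nu\le33,\qquad Q\le Y^7,\qquad T\ge Y^{19}.
\]
If $\nu\theta\ge39\theta-6$, then \eqref{power} with $j=2$ is sufficient. Otherwise $\theta>6/13$ and $\nu<39-6/\theta$. The last function is concave, with value $26$ and slope $169/6$ at $\theta=6/13$. So it remains to treat
\begin{equation}\label{range}
\theta=\tfrac6{13}+x,\qquad 0\le x\le\tfrac2{39},\qquad 26\le\nu\le26+29x,
\end{equation}
where the goal is $|W|\lessapprox Y^{21-39x}$.

Cut $[-T,T]$ into $O(Y^4)$ intervals of length $T_0=TY^{-4}$, and put $D_0=Q^2T_0=Y^{29}$. Twisting $a_n$ by a suitable $n^{it_0}$ turns each piece of $W$ into a $(Q,T_0)$-set. Split each piece into $O(\log D)$ parts, in each of which all non-empty $W_q$ have size in one range $[k,2k)$. From now on $W$ denotes one such part, and we must show that
\begin{equation}\label{goal}
|W|\lessapprox Y^{17-39x}.
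\end{equation}
We may assume that $|W|\ge Y^{17-39x}$. As $k\ge|W|/2Q$, we have
\[
\frac Mk\ll Y^{3+54x},\qquad \frac{(QT_0)^{1/2}}{k^{3/4}}\ll\frac{Q^{1/4}D_0^{1/2}}{|W|^{3/4}}\le Y^{7/2+30x}.
\]
Thus Proposition \ref{prop:energy}, with $T_0$ in place of $T$, has $\Lambda\ll Y^{7/2+54x}$ and $M^{1-2\sigma}\le Y^{-6-13x}$. It shows that $E(W_q)\le\mathcal Ek^3$ with
\[
\mathcal E\lessapprox Y^{-17/4+14x}+Y^{\frac85(-5/2+41x)}\ll Y^{-4+66x}.
\]

We have $Q^3\le N\le D_0$. We apply Proposition \ref{prop:LV}, again with $T_0$, to the square of the polynomial, normalized by the divisor bound. We may take $V\gtrapprox N^\sigma$, and $\Theta^6\ll Y^{2+39x}$. By \eqref{range}, the four terms are bounded by
\begin{align*}
N^{1-\theta}&\le Y^{(26+29x)(7/13-x)}\le Y^{14},\\
N^{2-3\theta}\Theta&\ll Y^{(26+29x)(8/13-3x)+1/3+13x/2}\le Y^{49/3-53x},\\
D_0^{4/3}Q^{1/3}N^{-2\theta}&\le Y^{41-24-52x}=Y^{17-52x},\\
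D_0N^{1-3\theta}\mathcal E^{1/2}&\lessapprox Y^{29-(10+78x)-2+33x}=Y^{17-45x}.
\end{align*}
Since $17-39x\ge15$, all four are acceptable for \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
By \eqref{classical} we may assume that $19/26\le\sigma\le59/78$. Apply Theorem \ref{LVThm} to the set given by Lemma \ref{lem:detect}, with $TD^{2\eta}$, $\sigma-21\eta$ and $\eta/2$ in place of $T$, $\sigma$ and $\eta$. We get $\mathcal N(\sigma;Q,T)\ll_\eta D^{26(1-\sigma)/11+O(\eta)}$, and we take $\eta$ small in terms of $\varepsilon$.
\end{proof}

\section{Preliminary}\label{sec:prelim}

The first lemma is the discrete form of Gallagher's hybrid large sieve; see \cite{Ga} and \cite[Chapter 7]{Mo}.

\begin{lemma}[Hybrid large sieve]\label{lem:LS}
For a $(Q,T)$-set $W$ and complex numbers $a_n$,
\[
\sum_{w\in W}\Big|\sum_{n\le N}a_nw(n)\Big|^2\lessapprox(D+N)\sum_{n\le N}|a_n|^2.
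\]
\end{lemma}

Fix a smooth function $h\ge0$, supported in $[1/2,5]$, with $h\ge1$ on $[1,4]$. For a character $\psi$ modulo $c$ and real $s,y$, put
\[
\widehat\psi(m)=\frac1c\sum_{a\bmod c}\psi(a)e\Big(\frac{am}c\Big),\qquad I_s(y)=\int h(u)u^{is}e(-yu)\,du.
\]
Note that $\widehat\psi(0)=0$ unless $\psi$ is principal, and that $I_s(0)\ll(1+|s|)^{-2}$. The next lemma is a form of the reflection principle used by Huxley \cite{Hu2} and Jutila \cite{Ju}.

\begin{lemma}[Reflection]\label{lem:reflect}
Let $\psi$ be a character modulo $c\le C$. Let $|s|\le6T$, $N\geq 1$ and $H\ge\max(1,D^\varepsilon CT/N)$. Then
\[
\sum_nh\Big(\frac nN\Big)\psi(n)\Big(\frac nN\Big)^{is}=N\sum_{|m|\le H}\widehat\psi(m)I_s\Big(\frac{Nm}c\Big)+O(D^{-100}).
\]
The terms with $m\neq0$ contribute
\[
\lessapprox N^{1/2}\int_\RR\int_0^1\Big|\sum_{1\le m\le H}\frac{\psi(m)m^{i(s+v)}e(m\alpha)}{m^{1/2}}\Big|\,\frac{\min(H,\|\alpha\|^{-1})}{1+v^2}\,d\alpha\,dv.
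\]
\end{lemma}

\begin{proof}
The first claim is Poisson summation, truncated by means of $I_s(y)\ll_A(T/|y|)^A$.

Let $\psi$ be induced by the primitive character $\psi^*$ modulo $c^*$, with Gauss sum $\mathfrak g$, and write $c=c^*l$. Detecting $(a,l)=1$ by M\"obius inversion gives
\[
\widehat\psi(m)=\frac{\mathfrak g}c\sum_{d\mid(m,l)}d\,\mu(l/d)\psi^*(l/d)\overline{\psi^*}(m/d).
\]
Next write $h(u)=\int\kappa(v)u^{-1/2+iv}dv$ with $\kappa$ a Schwartz function. Insert $e^{-\delta u}$ into the integral $I_s$ and let $\delta\to0$. For $y>0$ this gives
\[
I_s(\pm y)=\int_\RR\kappa(v)\,\Gamma(\tfrac12+i(s+v))\,(\pm2\pi iy)^{-1/2-i(s+v)}\,dv,
\]
and here $\Gamma(\frac12+iz)(\pm i)^{-iz}\ll1$ for real $z$. Since $|\mathfrak g|\,(d/c)\,(c/Nd)^{1/2}\le N^{-1/2}$, the terms with $m\neq0$ contribute
\[
\ll N^{1/2}\sum_{d\mid l}\int_\RR\Big|\sum_{1\le m\le H/d}\psi^*(m)m^{-1/2+i(s+v)}\Big|\frac{dv}{1+v^2}.
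\]
Write $m=m_0m'$ with $m_0\mid c^\infty$ and $(m',c)=1$. Then $\psi^*(m')=\psi(m')$ and $\sum m_0^{-1/2}\lessapprox1$. Finally, we detect the cut-off $m'\le H/dm_0$ by additive characters.
\end{proof}

For a finite set $W$ of points, let $\mathcal R(n,n')=\sum_{w\in W}w(n)\overline{w(n')}$. Expanding the square gives
\begin{equation}\label{majorant}
\sum_{w,w'\in W}\Big|\sum_na_nw(n)\overline{w'(n)}\Big|^2=\sum_{n,n'}a_n\overline{a_{n'}}\,|\mathcal R(n,n')|^2.
\end{equation}
So the left side does not decrease when each $a_n$ is replaced by a real number at least $|a_n|$. Let $S(N)$ be its value for $a_n=n^{-1/2}\one_{n\le N}$. Then $S$ is non-decreasing, and H\"older's inequality with the divisor bound gives, for fixed $j\geq 1$,
\begin{equation}\label{holder}
S(N)^j\lessapprox|W|^{2j-2}S(N^j).
\end{equation}
The following estimate is due to Heath-Brown \cite{HB2}. We need it for two different families, so we include a proof along his lines.

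\begin{lemma}[Double zeta sums]\label{lem:HB}
Let $W$ be a well-spaced set of points with $|t|\le3T$. Suppose that its characters either have a common modulus $q\le C$, or are all primitive of conductor at most $C^{1/2}$. Then
\[
S(N)\lessapprox|W|^2+|W|N+|W|^{5/4}(CT)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $P=CT$ and $N_1=ND^\varepsilon$, where we may assume that $N\ge1$. In both cases $\chi\overline{\chi'}$ is a character to a modulus at most $C$, and it is principal only for $\chi=\chi'$.

Split the inner sum of $S(N)$ into blocks $n\sim N'$ with $1/2\le N'\le N$. For each pair $w,w'$, at least half of the primes $p\sim N_1/N'$ satisfy $|w(p)w'(p)|=1$. Hence
\[
\frac1{N'}\sum_{w,w'}\Big|\sum_{n\sim N'}w(n)\overline{w'(n)}\Big|^2\lessapprox\frac1{N_1}\sum_{p\sim N_1/N'}\ \sum_{n,n'\sim N'}|\mathcal R(pn,pn')|^2.
\]
An integer in $(N_1,4N_1]$ has $O(\log D)$ prime factors, so \eqref{majorant} gives
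\[
S(N)\lessapprox\frac1{N_1}\sum_{w,w'}\Big|\sum_nh(n/N_1)w(n)\overline{w'(n)}\Big|^2.
\]
Apply Lemma \ref{lem:reflect} with $H=\max(1,P/N)$. The terms $m=0$ contribute $O(|W|N_1)$. By Cauchy--Schwarz and \eqref{majorant}, the others contribute $\lessapprox S(H)$. Together with \eqref{holder}, this shows that
\begin{equation}\label{recursion}
S(N)\lessapprox|W|^2+|W|N+|W|\,S(P^2/N^2)^{1/2}.
\end{equation}

If $N\ge P^{2/3}$, then $S(P^2/N^2)\le S(N)$, and \eqref{recursion} gives $S(N)\lessapprox|W|^2+|W|N$. If $N<P^{2/3}$, we use this bound for $S(P^2/N^2)$ in \eqref{recursion}. Thus for all $N$,
\[
S(N)\lessapprox|W|^2+|W|N+|W|^{3/2}P/N.
\]
This proves the lemma for $N\ge P^{1/2}|W|^{1/4}$. Monotonicity gives the remaining range.
\end{proof}

\section{Proof of Proposition \ref{prop:LV}}\label{sec:LV}

\subsection{The Gram matrix}
For $w=(\chi,t)$ and $w'=(\chi',t')$ in $W$, let
\[
G(w,w')=\sum_nh\Big(\frac nN\Big)\chi(n)\overline{\chi'(n)}\Big(\frac nN\Big)^{i(t-t')}.
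\]
This matrix is positive semi-definite, and it dominates the matrix obtained by replacing $h$ with $\one_{(1,4]}$. By duality, its operator norm satisfies
\begin{equation}\label{duality}
|W|V^2\le\sum_{w\in W}\Big|\sum_{N<n\le 4N}b_nw(n)\Big|^2\ll N\|G\|.
\end{equation}
Put $H=D^{1+\varepsilon}/N$, and regard $\chi\overline{\chi'}$ as a character modulo the least common multiple $[q,q']\le Q^2$ of the conductors. By Lemma \ref{lem:reflect}, we have $G=G_0+G_1$ up to entries of size $O(D^{-100})$, where $G_0$ is the term $m=0$ and
\begin{equation}\label{G1}
G_1(w,w')=N\sum_{0<|m|\le H}\widehat{\chi\overline{\chi'}}(m)\,I_{t-t'}\Big(\frac{Nm}{[q,q']}\Big).
\end{equation}
Both matrices are Hermitian. The entries of $G_0$ are $O(N\one_{\chi=\chi'}(1+|t-t'|)^{-2})$, so $\|G_0\|\ll N$. As $|W|\ll D$, there is a constant $B$ with $\|G-G_1\|\le BN$.

Every eigenvalue $\lambda$ of $G_1$ is therefore at least $-BN$, and the largest is at least $\|G\|-BN$. In the identity $\sum_\lambda\lambda^2(\lambda+BN)=\tr G_1^3+BN\tr G_1^2$, all terms on the left are non-negative. It follows that
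\begin{equation}\label{traces}
\|G\|^3\ll N^3+N\tr G_1^2+|\tr G_1^3|.
\end{equation}

\subsection{The quadratic trace}
The second part of Lemma \ref{lem:reflect}, Cauchy--Schwarz and \eqref{majorant} give $\tr G_1^2\lessapprox NS(H)$. By \eqref{holder} with $j=6$ and Lemma \ref{lem:HB} with $C=Q^2$, we obtain
\begin{equation}\label{quadratic}
\tr G_1^2\lessapprox N|W|^2\Theta.
\end{equation}

\subsection{The cubic trace}

\begin{prop}\label{prop:cubic}
Let $W$ be any $(Q,T)$-set, and let $Q^3\le N\le D$. Then
\[
|\tr G_1^3|\lessapprox\Big(\sum_{q\le Q}|W_q|^{1/2}\Big)\Big(D^2|W|+DN\sum_{q\le Q}E(W_q)^{1/2}\Big).
\]
\end{prop}

Granting this for the moment, we can conclude.

\begin{proof}[Proof of Proposition \ref{prop:LV}]
We have $\sum_q|W_q|^{1/2}\le(Q|W|)^{1/2}$. At most $|W|/k$ of the sets $W_q$ are non-empty, so also
\[
\sum_q|W_q|^{1/2}\sum_qE(W_q)^{1/2}\ll|W|^2\mathcal E^{1/2}.
\]
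Hence \eqref{duality}, \eqref{traces}, \eqref{quadratic} and Proposition \ref{prop:cubic} give
\[
\frac{|W|^3V^6}{N^3}\lessapprox N^3+N^2|W|^2\Theta+D^2Q^{1/2}|W|^{3/2}+DN|W|^2\mathcal E^{1/2}.
\]
Each term on the right leads to the corresponding term in the proposition.
\end{proof}

\section{Proof of Proposition \ref{prop:cubic}}\label{sec:cubic}

\subsection{Two elementary lemmas}
The first lemma lets us average over residue classes without any coprimality assumption on the moduli.

\begin{lemma}\label{lem:den}
For $\alpha\in\mathbb Q$ and an integer $r\ge1$,
\[
\sum_{j\bmod r}\frac1{\den(\alpha+j/r)}\le\frac{\tau(r)}{\den(r\alpha)}.
\]
\end{lemma}

\begin{proof}
If $n=\den(\alpha+j/r)$, then $n=l\den(r\alpha)$ with $l=(n,r)$. Two residues $j,j'$ giving the same $n$ satisfy $r\mid n(j-j')$, so there are at most $l$ of them. Thus each divisor $l$ of $r$ contributes at most $1/\den(r\alpha)$.
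\end{proof}

The second takes the place of the estimates for sums over affine maps in \cite{GM} and \cite{CGL}.

\begin{lemma}\label{lem:circle}
Let $F,F'\in L^2(\RR/\ZZ)$ be non-negative, and let $\delta\ge1/D$. Uniformly in the integer $d\ge1$,
\begin{multline*}
\sum_{0<|m|,|m'|\le H}\iint F(y)F'(y')\,\one_{\|d(my+m'y')\|\le\delta}\,dy\,dy'\\
\lessapprox\delta\big(H^2\|F\|_1\|F'\|_1+H\|F\|_2\|F'\|_2\big).
\end{multline*}
\end{lemma}

\begin{proof}
This is trivial for $\delta\ge1/4$. Otherwise let $J=\lfloor1/(2\delta)\rfloor$. The Fej\'er kernel gives $\one_{\|z\|\le\delta}\ll\delta\sum_{|l|<J}(1-|l|/J)e(lz)$. So the left side is
\[
\ll\delta\sum_{|l|<J}\Big|\sum_{0<|m|\le H}\widehat F(dlm)\Big|\,\Big|\sum_{0<|m'|\le H}\widehat{F'}(dlm')\Big|.
\]
The term $l=0$ gives the first part of the bound. By Cauchy--Schwarz, the divisor bound for $lm$ and Parseval's identity,
\[
\sum_{0<|l|<J}\Big|\sum_{0<|m|\le H}\widehat F(dlm)\Big|^2\le2H\sum_{0<|l|<J}\ \sum_{0<|m|\le H}|\widehat F(dlm)|^2\lessapprox H\|F\|_2^2.
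\]
The same holds for $F'$, and Cauchy--Schwarz in $l$ gives the second part.
\end{proof}

\subsection{Reduction to two moduli}
We expand
\[
\tr G_1^3=\sum_{q_1,q_2,q_3\le Q}\ \sum_{w_i\in W_{q_i}}G_1(w_2,w_3)G_1(w_3,w_1)G_1(w_1,w_2),
\]
and insert \eqref{G1} into the three factors, with frequencies $m_1,m_2,m_3$ in this order. Put
\[
c_1=[q_2,q_3],\quad c_2=[q_3,q_1],\quad c_3=[q_1,q_2],\quad L=[q_1,q_2,q_3],\quad \xi_i=m_i/c_i.
\]
Suppose that a prime $p$ divides two conductors $q,q'$ to different powers. Then the $p$-component of the character $\chi\overline{\chi'}$ modulo $[q,q']$ is primitive, so its Fourier coefficients vanish at multiples of $p$. We may therefore restrict to \emph{admissible} $\mathbf m$, meaning that
\begin{equation}\label{admissible}
0<|m_i|\le H\quad\text{and}\quad(m_i,c_i/q_j)=1\quad\text{for all }j\neq i.
\end{equation}

Open the Fourier coefficients and the integrals $I_s$, and lift each reduced residue modulo $c_i$ to the reduced residues modulo $L$. After summing over the $w_i$, the contribution of given $\mathbf q$ and $\mathbf m$ is
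\begin{equation}\label{opened}
N^3\prod_{i=1}^3\frac{\phi(c_i)}{c_i}\EE_{a_1,a_2,a_3\,(L)}e(\boldsymbol\xi\cdot\mathbf a)\int_{\RR^3}h(u_1)h(u_2)h(u_3)\,\Phi(\mathbf u,\mathbf a)\,e(-N\boldsymbol\xi\cdot\mathbf u)\,d\mathbf u,
\end{equation}
where, with $R_q$ as in \eqref{Rdef},
\[
\Phi(\mathbf u,\mathbf a)=R_{q_1}\Big(\frac{u_3}{u_2},a_3\overline{a_2}\Big)R_{q_2}\Big(\frac{u_1}{u_3},a_1\overline{a_3}\Big)R_{q_3}\Big(\frac{u_2}{u_1},a_2\overline{a_1}\Big).
\]

The function $\Phi$ is unchanged when $\mathbf a$ is multiplied by a unit modulo $L$. Averaging over this unit replaces $e(\boldsymbol\xi\cdot\mathbf a)$ by the normalized Ramanujan sum $\mu(n)/\phi(n)\lessapprox1/n$, where $n=\den(\boldsymbol\xi\cdot\mathbf a)$. Likewise $\Phi$ is unchanged when $\mathbf u$ is scaled. We put $\mathbf u=u_2\mathbf v$ with $\mathbf v=(v_1,1,v_3)$ and $v_1,v_3\in[1/10,10]$, and integrate by parts in $u_2$. This gives a factor $O_A((1+N|\boldsymbol\xi\cdot\mathbf v|)^{-A})$. To restore symmetry, we insert a dummy integration over $u_2\in[1,2]$ and return to $\mathbf u$. Thus \eqref{opened} is
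\[
\lessapprox N^3\EE_{a_1,a_2,a_3\,(L)}\int_{[1/10,20]^3}\frac{|\Phi(\mathbf u,\mathbf a)|}{\den(\boldsymbol\xi\cdot\mathbf a)\,(1+N|\boldsymbol\xi\cdot\mathbf u|)^A}\,d\mathbf u.
\]

Now use $|\Phi|\le|R_{q_3}||R_{q_1}|^2+|R_{q_3}||R_{q_2}|^2$, with the same arguments as in $\Phi$. We have $|R_q(1/v,\overline a)|=|R_q(v,a)|$, and \eqref{admissible} is symmetric. So after summation over $\mathbf q$ and $\mathbf m$, the two terms are exchanged by swapping the indices $1$ and $2$, and it suffices to treat the first. In it we substitute $\mathbf u=u_2\mathbf v$ once more, as well as $\mathbf a=a_2\mathbf b$ with $\mathbf b=(b_1,1,b_3)$. Let $\mathcal V=[1/200,200]$ and $\Delta=D^\varepsilon/N$. Taking $A$ large, we arrive at
\begin{equation}\label{toB}
|\tr G_1^3|\lessapprox 1+N^3\sum_{q_1,q_3\le Q}\mathcal B(q_1,q_3),
\end{equation}
where, with $f=|R_{q_3}|$ and $g=|R_{q_1}|^2$,
\begin{equation}\label{Bdef}
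\mathcal B(q_1,q_3)=\sum_{q_2\le Q}\ \sum_{\mathbf m\text{ adm.}}\ \EE_{b_1,b_3\,(L)}\iint_{\mathcal V^2}f(v_1,b_1)g(v_3,b_3)\frac{\one_{|\boldsymbol\xi\cdot\mathbf v|\le\Delta}}{\den(\boldsymbol\xi\cdot\mathbf b)}\,dv_1\,dv_3.
\end{equation}

\subsection{Estimates for $\mathcal B(q_1,q_3)$}
Norms of $f$ and $g$ are taken with respect to Lebesgue measure on $\mathcal V$ and the average over reduced residues.

\begin{lemma}\label{lem:B}
If $Q^3\le N\le D$, then
\[
\mathcal B(q_1,q_3)\lessapprox\frac1N\big(H^2\|f\|_1\|g\|_1+H\|f\|_2\|g\|_2\big).
\]
\end{lemma}

\begin{proof}
The modulus $c=c_2=[q_1,q_3]$ is now fixed. For each $q_2$, define
\[
r=L/c,\qquad c_1'=c_1/r,\qquad c_3'=c_3/r.
\]
A prime $p$ divides $r$ exactly when it divides $q_2$ to a higher power than it divides $c$. In that case it divides $c_1'$, $c_3'$ and $c$ to the same power, and $p\nmid m_1$ by \eqref{admissible}. Every other prime divides $q_2$ to at most the power to which it divides $c$. Consequently $c_1',c_3'$ are integers, and
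\begin{equation}\label{divis}
q_3\mid c_1'\mid c,\qquad q_1\mid c_3'\mid c,\qquad q_2\mid cr,\qquad(m_1c/c_1',r)=1.
\end{equation}

\emph{Step 1: averaging over $b_1$.} Fix $b_3$, and fix $b_1$ modulo $c$. This fixes the residues on which $f$ and $g$ depend. There are $\phi(L)/\phi(c)\ge\phi(r)$ reduced residues modulo $L$ of the form $b_1+cj$ with $j$ modulo $r$. Replacing $b_1$ by $b_1+cj$ adds $m_1(c/c_1')j/r$ to $\boldsymbol\xi\cdot\mathbf b$. Moreover
\[
r\,\boldsymbol\xi\cdot\mathbf b=\frac{m_1b_1}{c_1'}+\frac{rm_2}c+\frac{m_3b_3}{c_3'}
\]
has denominator dividing $c$, and modulo $1$ it does not depend on $j$. By \eqref{divis} and Lemma \ref{lem:den}, we may therefore replace $1/\den(\boldsymbol\xi\cdot\mathbf b)$ in \eqref{Bdef} by
\[
\frac{\tau(r)}{\phi(r)\den(r\,\boldsymbol\xi\cdot\mathbf b)}\lessapprox\sum_{d\mid c}\frac1{dr}\,\one_{dr\,\boldsymbol\xi\cdot\mathbf b\in\ZZ}.
\]

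\emph{Step 2: removing $q_2$ and $m_2$.} Define two points of $\RR/\ZZ$ by
\[
y_1=\frac{v_1-b_1}{c_1'},\qquad y_3=\frac{v_3-b_3}{c_3'}.
\]
Then $r\,\boldsymbol\xi\cdot(\mathbf v-\mathbf b)\equiv m_1y_1+m_3y_3$ modulo $1$. So the conditions $|\boldsymbol\xi\cdot\mathbf v|\le\Delta$ and $dr\,\boldsymbol\xi\cdot\mathbf b\in\ZZ$ imply both
\begin{align}
\|d(m_1y_1+m_3y_3)\|&\le dr\Delta,\label{cond1}\\
\Big|rm_2+\frac{c\,m_1v_1}{c_1'}+\frac{c\,m_3v_3}{c_3'}\Big|&\le L\Delta\le D^\varepsilon.\label{cond2}
\end{align}
In the last step we used $L\le Q^3\le N$.

Fix the divisors $c_1',c_3',d$ of $c$ and a dyadic range $r_0\le r<2r_0$. There are $\lessapprox1$ such choices. We weaken \eqref{cond1} by replacing $r$ with $2r_0$, after which it involves neither $q_2$ nor $m_2$. The averages over $b_1$ and $b_3$ may now be taken modulo $c_1'$ and $c_3'$.

Given $m_1,m_3,v_1,v_3$, condition \eqref{cond2} leaves $\lessapprox1$ values for the integer $rm_2$. This integer is non-zero, so there are $\lessapprox1$ pairs $(r,m_2)$, and then $\lessapprox1$ values of $q_2\mid cr$. Hence, for some choice of $c_1',c_3',d,r_0$,
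\begin{equation}\label{Bcircle}
\mathcal B(q_1,q_3)\lessapprox\frac1{dr_0}\sum_{0<|m_1|,|m_3|\le H}\iint F(y_1)F'(y_3)\,\one_{\|d(m_1y_1+m_3y_3)\|\le2dr_0\Delta}\,dy_1\,dy_3.
\end{equation}
Here $F$ is the density of the image of the measure $\EE_{b_1\,(c_1')}f(v_1,b_1)\,dv_1$ under $(v_1,b_1)\mapsto y_1$, and $F'$ is obtained from $g$ and $c_3'$ in the same way.

\emph{Step 3: norms on the circle.} Explicitly,
\[
F(y)=\frac{c_1'}{\phi(c_1')}\sum f(v,b),
\]
summed over $v\in\mathcal V$ and reduced residues $b$ modulo $c_1'$ with $(v-b)/c_1'\equiv y$ modulo $1$. The point $y$ determines $v$ modulo $1$, and then $v$ determines $b$. So the sum has $O(1)$ terms. It follows that $\|F\|_1=\|f\|_1$ and $\|F\|_2\lessapprox\|f\|_2$, and similarly for $F'$ and $g$. We apply Lemma \ref{lem:circle} to \eqref{Bcircle} with $\delta=2dr_0\Delta$. The factor $dr_0$ cancels, and the lemma follows.
\end{proof}

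\begin{proof}[Proof of Proposition \ref{prop:cubic}]
We may assume that $W$ is non-empty. In the variable $z=\log v$, majorize the indicator function of $\mathcal V$ by a Schwartz function $\omega\geq 0$ such that $\int\omega(z)e^{itz}dz=0$ for $|t|\ge1$. Orthogonality of characters and well-spacing then give
\[
\|R_q\|_2^2\ll|W_q|,\qquad\|R_q\|_4^4\ll E(W_q).
\]
Thus $\|f\|_1\ll\|f\|_2\ll|W_{q_3}|^{1/2}$, while $\|g\|_1\ll|W_{q_1}|$ and $\|g\|_2\ll E(W_{q_1})^{1/2}$. We insert Lemma \ref{lem:B} into \eqref{toB} and recall that $NH=D^{1+\varepsilon}$.
\end{proof}

\section{Estimates for the energy}\label{sec:energy}

It remains to prove Proposition \ref{prop:energy}. The argument is a simplified form of the energy estimate of Guth--Maynard \cite{GM}. Write $E=E(W_q)=\mathcal Ek^3$, so that $\mathcal E\ll1$, and put
\[
\mathcal R(n,n')=\sum_{w\in W_q}w(n)\overline{w(n')},\qquad\Sigma_j=\sum_{n,n'\sim M}|\mathcal R(n,n')|^j.
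\]
By \eqref{separate} and Cauchy--Schwarz, any complex numbers $z_n$ satisfy
\begin{equation}\label{local}
\sup_{|s|\le1}\Big|\sum_{n\sim M}z_nn^{is}\Big|^2\ll\int_\RR\Big|\sum_{n\sim M}z_nn^{iv}\Big|^2\frac{dv}{1+v^2}.
\end{equation}

\subsection{Reduction to moments}
In a quadruple counted by $E$, the points $w_1,w_2,w_3$ leave $O(1)$ choices for $w_4$. We apply \eqref{large} at $w_4$ and then \eqref{local}, obtaining
\[
EM^{2\sigma}\ll\int_\RR\ \sum_{w_1,w_2,w_3\in W_q}\Big|\sum_{n\sim M}a_nn^{iv}w_1(n)w_2(n)\overline{w_3(n)}\Big|^2\frac{dv}{1+v^2}.
\]
Expanding the square and using $|a_n|\le1$, we find that
\begin{equation}\label{third}
EM^{2\sigma}\ll\Sigma_3\le(\Sigma_2\Sigma_4)^{1/2}.
\end{equation}
By \eqref{majorant} and Lemma \ref{lem:HB} with $C=q$,
\begin{equation}\label{second}
\Sigma_2\lessapprox Mk^2\Lambda.
\end{equation}

\subsection{The fourth moment}
To a pair $(w_1,w_2)\in W_q^2$ attach the point $p=(\chi_1\overline{\chi_2},\lfloor t_1-t_2\rfloor)$, and let $\rho(p)$ be the number of pairs attached to $p$. Then $\sum\rho(p)=k^2$ and $\sum\rho(p)^2\le E$. For $\ell$ a power of $2$, let $U_\ell=\{p:\ell\le\rho(p)<2\ell\}$. This is a well-spaced set of points modulo $q$ with $|t|\le3T$, and
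\begin{equation}\label{Usize}
\ell|U_\ell|\le k^2,\qquad\ell^2|U_\ell|\le E.
\end{equation}

Write $|\mathcal R(n,n')|^2$ as a sum over pairs $(w_1,w_2)$, and split it into $O(\log D)$ parts according to $\ell$. We apply Cauchy--Schwarz in $\ell$, expand the square and sum over $n,n'$. Removing the fractional parts of the differences $t_1-t_2$ by \eqref{local}, we get
\[
\Sigma_4\lessapprox\max_\ell\ \ell^2\int_\RR\ \sum_{p,p'\in U_\ell}\Big|\sum_{n\sim M}n^{iv}p(n)\overline{p'(n)}\Big|^2\frac{dv}{1+v^2}.
\]
By \eqref{majorant}, Lemma \ref{lem:HB} and \eqref{Usize},
\begin{align*}
\Sigma_4&\lessapprox\max_\ell\ \ell^2M\big(|U_\ell|^2+|U_\ell|M+|U_\ell|^{5/4}(qT)^{1/2}\big)\\
&\le M\big(k^4+EM+E^{3/4}k(qT)^{1/2}\big)\ll Mk^4(1+\mathcal E^{3/4}\Lambda).
\end{align*}
Inserting this and \eqref{second} into \eqref{third} gives
\[
\mathcal E\lessapprox M^{1-2\sigma}\Lambda^{1/2}+M^{1-2\sigma}\Lambda\,\mathcal E^{3/8}.
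\]
If the second term dominates, then $\mathcal E\lessapprox(M^{1-2\sigma}\Lambda)^{8/5}$. This proves Proposition \ref{prop:energy}. \qed

\begin{thebibliography}{99}

\bibitem{Bo} E.~Bombieri, \emph{On the large sieve}, Mathematika \textbf{12} (1965), 201--225.

\bibitem{CGL} B.~Chen, V.~Gupta and Y.~C.~Li, \emph{Large value estimates for Dirichlet polynomials with characters and zero density of Dirichlet $L$-functions}, arXiv:2507.08296.

\bibitem{Ga} P.~X.~Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GM} L.~Guth and J.~Maynard, \emph{New large value estimates for Dirichlet polynomials}, Ann. of Math. (2) \textbf{203} (2026), 623--675.

\bibitem{HB1} D.~R.~Heath-Brown, \emph{The density of zeros of Dirichlet's $L$-functions}, Canad. J. Math. \textbf{31} (1979), 231--240.

\bibitem{HB2} D.~R.~Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) \textbf{20} (1979), 8--18.

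\bibitem{Hu1} M.~N.~Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{Hu2} M.~N.~Huxley, \emph{Large values of Dirichlet polynomials II}, Acta Arith. \textbf{27} (1975), 159--169; \emph{III}, Acta Arith. \textbf{26} (1975), 435--444.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, Providence, RI, 2004.

\bibitem{Ju} M.~Jutila, \emph{Zero-density estimates for $L$-functions}, Acta Arith. \textbf{32} (1977), 55--62.

\bibitem{Mo} H.~L.~Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, Berlin, 1971.

\end{thebibliography}

\end{document}
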